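# Rigidity of free Araki–Woods factors with non-mixing continuous spectrum

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the joint spectral measure class is an isomorphism invariant of a free Araki–Woods factor whenever the continuous part of the underlying representation of $\mathbb R$ is not mixing. For a large class of representations without eigenvectors, the factor determines the representation itself, multiplicity included, and every automorphism is a Bogoljubov automorphism up to an inner one. This class contains the representations whose spectral measure is generic or is the Cantor measure.

## 1. Introduction

Let $U$ be a strongly continuous orthogonal representation of $\mathbb R$ on a separable real Hilbert space. Shlyakhtenko [Sh97] associated to $U$ the free Araki–Woods algebra $\Gamma(U)$ with its free quasi-free state $\varphi_U$. The representation is determined by the class of a finite symmetric spectral measure $\mu_U$ and a multiplicity function $m$, and we also write $\Gamma(\mu_U,m)$. The *joint measure class*
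$$\rho_U=\bigvee_{k\ge0}\mu_U^{*k},\qquad \mu_U^{*0}=\delta_0,$$
is the spectral type of the modular group of $\varphi_U$. The classification problem asks what $\Gamma(U)$ remembers about $U$.

### Previous results

Shlyakhtenko [Sh97] classified the type III factors arising from almost periodic $U$. Houdayer, Shlyakhtenko and Vaes proved the following.

**Theorem** [HSV, Theorem A]. *If $\Gamma(U)\cong\Gamma(V)$ and $\mu_V$ has an atom other than $0$, then there is a state-preserving isomorphism. In particular $\rho_U\sim\rho_V$.*

They deduced a complete classification of a family of measures with atoms. They also showed that the multiplicity of an atom at $0$ can matter (see also [Sh03]). Isono [Is26] recently extended their method to $q$-Araki–Woods factors. The method needs a non-amenable centralizer, that is, an almost periodic part of dimension at least two. When $\mu_U$ has no atoms, all centralizers are amenable [HSV, Corollary C].

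For atomless measures, the known non-isomorphism results come from Connes' $\tau$-invariant [Sh04, Va05, STV19] and from properties of the continuous core [Sh04, Ho10, Ha18]. To my knowledge, there was no atomless case in which the factor was known to determine the representation, or even to depend on the multiplicity function.

### New results

A finite measure is *Rajchman* if its Fourier transform vanishes at infinity. Thus $\mu_V$ is Rajchman exactly when $V$ is mixing.

**Theorem A.** *Suppose that the continuous part of $\mu_V$ is not Rajchman. If $U$ is any representation with $\Gamma(U)\cong\Gamma(V)$, then $\rho_U\sim\rho_V$.*

Let $\Sigma(V)$ be the weak operator closure of $\{V_t:t\in\mathbb R\}$. Call $T$ a *strict contraction* if $\|T\xi\|<\|\xi\|$ for all $\xi\ne0$. The *visible part* $V^{\rm vis}$ is the restriction of $V$ to the closed span of the spaces $(\ker T)^\perp$, where $T$ ranges over the strict contractions in $\Sigma(V)$. We write $s(\xi)$ for the canonical generators, recalled in Section 2.

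**Theorem B.** *Suppose that $V^{\rm vis}\neq0$. Let $U$ be any representation and $\pi:\Gamma(V)\to\Gamma(U)$ any isomorphism.*

1. *There is a unitary $v$, unique up to a scalar, such that $\pi'=\operatorname{Ad}v^*\circ\pi$ preserves the free quasi-free states.*
2. *There is an orthogonal equivalence $O$ from $V^{\rm vis}$ onto $U^{\rm vis}$ with $\pi'(s(\xi))=s(O\xi)$ on the generators of $\Gamma(V^{\rm vis})$.*
3. *If $V^{\rm vis}=V$, then $U^{\rm vis}=U$. Consequently, for such $V$,*
$$\Gamma(U)\cong\Gamma(V)\iff U\cong V,$$
*and $\operatorname{Out}(\Gamma(V))$ is isomorphic to the group of orthogonal operators commuting with $V$.*

**Corollary C.** *We have $V^{\rm vis}=V$, whatever the multiplicity function, in each of the following cases.*

- (a) *$\mu_V$ is atomless, is not Rajchman, and is the law of an almost surely convergent sum of independent discrete random variables.*
- (b) *$\mu_V$ belongs to a certain dense $G_\delta$ set of symmetric probability measures on $[-1,1]$.*
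- (c) *$\mu_V\ll\bigvee_{k\ge1}\mu^{*k}$ for some $\mu$ as in (a) or (b).*
- (d) *$V$ is mildly mixing and has no nonzero mixing subrepresentation.*

For example, let $\mu$ be the Cantor measure, the law of $\sum_{j\ge1}\pm3^{-j}$. The free powers
$$\Gamma(\mu,n)=(\Gamma(\mu,1),\varphi)^{*n},\qquad n=1,2,\dots,\infty,$$
are pairwise non-isomorphic, and $\operatorname{Out}(\Gamma(\mu,n))\cong L^0((0,\infty),\mu;\mathcal U(\ell^2_n))$. This contrasts with the recently announced isomorphism of the free group factors [OAI26]. Moreover $\Gamma(\mu,\infty)\not\cong\Gamma(\mu+\mu*\mu,\infty)$. So the joint measure class is not a complete invariant, even for atomless measures of infinite multiplicity.

These theorems do not cover the case where the continuous part of the measure is Rajchman. For mixing representations, the invariance of $\rho_U$ remains open.

### Method

We start from the idea used by Keneda and Shlyakhtenko [KS20], following [HSV], for tracial Bogoljubov flows. Rigidity forces an intertwiner for the cocycle relating two flows, the intertwiner identifies corners, and the spectral measure class is read off from those corners. We apply this to the Connes cocycle of two free quasi-free states.

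In [KS20, HSV] the rigidity comes from a non-amenable fixed point algebra. Here the fixed point algebra may be trivial. We show instead that a single nonzero weak limit of the $V_t$ on the continuous part gives spectral gap along a sequence of times (Section 3). Comparing the two Fock space structures along two such sequences then produces the intertwiner (Section 4).

We use Popa's spectral gap principle [Po08], the malleable deformation of free Araki–Woods factors [HR11], and Connes' $2\times2$ matrix trick [Co73]. Weak limits of characters are a classical tool in harmonic analysis [HMP86].

## 2. Preliminaries

Inner products are linear in the first variable. Limits of operators are weak operator limits unless stated otherwise.

### Fock spaces

Let $H$ be the complexified representation space of $U$, with conjugation $I$, and write $U_t=e^{itD}$. Let $H_c$ be the orthogonal complement of the eigenvectors.

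On $\mathcal F(H)=\mathbb C\Omega\oplus\bigoplus_{k\ge1}H^{\otimes k}$, let $\ell(h)$ and $r(h)$ be the left and right creation operators, and let $\Pi_k$ be the projection onto $H^{\otimes k}$. Then
$$\ell(h)^*\ell(g)=r(h)^*r(g)=\langle g,h\rangle,\qquad[\ell(h),r(g)]=0,\qquad[\ell(h)^*,r(g)]=\langle g,h\rangle\Pi_0.\tag{2.1}$$
For $h\in\operatorname{dom}e^{D/2}$ put $h^\sharp=Ie^{D/2}h$ and $s(h)=\ell(h)+\ell(h^\sharp)^*$. These operators generate $\Gamma(U)$, and $\varphi_U$ is the vector state of $\Omega$. For a contraction $S$ on $H$ put $\mathcal F(S)=\bigoplus_kS^{\otimes k}$.

We use the following standard facts [Sh97, Va05].

**(F1)** The vector $\Omega$ is cyclic and separating, $\Delta^{it}=\mathcal F(U_t)$, and $J(h_1\otimes\dots\otimes h_k)=Ih_k\otimes\dots\otimes Ih_1$. Hence the right action $\zeta b=Jb^*J\zeta$ satisfies
$$\zeta\, s(h)=\big(r(e^{D/2}h)+r(Ih)^*\big)\zeta.$$

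**(F2)** If $U$ is nontrivial, $\Gamma(U)$ is a type III factor. If $U$ is trivial, $\Gamma(U)$ is finite, and it is diffuse unless $H=0$.

**(F3)** Let $H_1\subset H$ be invariant under $U$ and $I$, and put $H_0=H\ominus H_1$. The subalgebra $\Gamma(H_1)$ generated by the $s(h)$ with $h\in H_1$ equals $\{x\in\Gamma(U):x\Omega\in\mathcal F(H_1)\}$. Cutting a word at its first and last letters from $H_0$ gives
$$\mathcal F(H)\ominus\mathcal F(H_1)=\mathcal F(H_1)\otimes\mathcal K\otimes\mathcal F(H_1),\qquad\mathcal K=H_0\oplus\big(H_0\otimes\mathcal F(H)\otimes H_0\big).$$
The left and right actions of $\Gamma(H_1)$ are the standard ones on the outer legs, and $\Delta^{it}$ acts diagonally.

### Weak limits

Tensor products of bounded weakly convergent nets, of vectors or of operators, converge weakly to the tensor product of the limits. Also, if unitaries $X_n$ converge weakly to $X$, then
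$$X_n\zeta\text{ converges in norm}\iff X^*X\zeta=\zeta.\tag{2.2}$$
The set $\Sigma(U)$ is a compact metrizable abelian semigroup, closed under adjoints. Its elements are Borel functions of $D$, and they commute with $I$.

**Lemma 1.** *Let $V$ be a unitary representation of $\mathbb R$ on a separable Hilbert space that has no eigenvectors and is not mixing. Then $V_{t_n}\to T$ for some sequence with $|t_n|\to\infty$, where $T$ is nonzero and not isometric.*

*Proof.* Suppose that every element of $G=\Sigma(V)\setminus\{0\}$ is isometric, hence unitary. The weak and strong topologies agree on unitaries, so $G$ is a topological group. It is locally compact, being open in $\Sigma(V)$, and $t\mapsto V_t$ has dense range in it.

By Weil's lemma [HeRo, Theorem 9.1], a continuous homomorphism from $\mathbb R$ with dense range in a locally compact group $G$ is a topological isomorphism unless $G$ is compact. If it is an isomorphism, then $V_t\to0$ as $|t|\to\infty$. If $G$ is compact, then $V$ has eigenvectors. Both are excluded.

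So $\Sigma(V)$ contains a nonzero, non-isometric $T$. Any sequence with $V_{t_n}\to T$ satisfies $|t_n|\to\infty$. ∎

### Two Fock structures

In Sections 3–7 we identify $M=\Gamma(U)$ with $\Gamma(V)$ by a given isomorphism. Let $H,K$ be the complexified representation spaces of $U,V$, and let $\varphi,\psi$ be the two free quasi-free states. By uniqueness of the standard form,
$$L^2(M)=\mathcal F(H)=\mathcal F(K),$$
with vacuum vectors $\Omega_\varphi$ and $\Omega_\psi$. A subscript $\psi$ refers to the structure $\mathcal F(K)$. The unadorned symbols $\ell,r,s,\Pi_k$ refer to $\mathcal F(H)$.

Let $u_t=[D\psi:D\varphi]_t$ be the Connes cocycle, so that $\sigma^\psi_t=\operatorname{Ad}u_t\circ\sigma^\varphi_t$. Comparing canonical implementations gives
$$\Delta_\psi^{it}\zeta=u_t(\Delta_\varphi^{it}\zeta)u_t^*.\tag{2.3}$$
The operators $W_t=u_t\Delta_\varphi^{it}$ form a unitary representation of $\mathbb R$. Interchanging the two structures replaces $W_t$ by $JW_tJ$.

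## 3. Spectral gap along a sequence

Call a bounded sequence $(\zeta_n)$ in $L^2(M)$ *tight* if
$$\lim_{N\to\infty}\ \sup_n\sum_{k>N}\|\Pi_k\zeta_n\|^2=0.$$

**Lemma 2.** *If $V_{t_n}\to T$ and $T|_{K_c}\ne0$, then $(\Delta_\psi^{it_n}\zeta)_n$ is tight for every $\zeta\in L^2(M)$.*

*Proof.* Regard $M$ as the first copy inside $\tilde M=\Gamma(U\oplus U)$, which has modular objects $\tilde\Delta$ and $\tilde\sigma$. Let $e$ be the projection of $L^2(\tilde M)$ onto $L^2(M)$. Let $\Theta_\varepsilon$ be the second quantization of the rotation of $H\oplus H$ by the angle $\varepsilon$. It commutes with $\tilde\Delta^{it}$ and $J$, and it implements an automorphism $\theta_\varepsilon$ of $\tilde M$.

For $\zeta\in L^2(M)$ we have $e\Theta_\varepsilon\zeta=\sum_k\cos^k(\varepsilon)\Pi_k\zeta$. Therefore
$$\|(1-e)\Theta_\varepsilon\zeta\|^2=\sum_k(1-\cos^{2k}\varepsilon)\|\Pi_k\zeta\|^2,\qquad\|\Theta_\varepsilon\zeta-\zeta\|^2=2\sum_k(1-\cos^k\varepsilon)\|\Pi_k\zeta\|^2.$$
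A bounded sequence is thus tight if and only if either quantity tends to $0$ uniformly along it as $\varepsilon\to0$.

*Step 1: the vectors $\zeta_t=u_t\Delta_\varphi^{it}\Omega_\psi=\Omega_\psi u_t$ are tight along $(t_n)$.*

Write $V_t=e^{itD_\psi}$ and $T=\chi(D_\psi)$. Choose $c\ne0$ and a bounded Borel set $E$, of positive $\mu_V$-measure and containing no atom, on which $|\chi-c|\le|c|/2$. Put $C=\sup_{x\in E}e^{|x|/2}$.

Fix $k$. Choose unit vectors $\xi_1,\dots,\xi_k\in K$ in the spectral subspaces of $k$ disjoint subsets of $E$. Put
$$x_j=s_\psi(\xi_j)^*=\ell_\psi(\xi_j)^*+\ell_\psi(\xi_j^\sharp),\qquad y_j=s_\psi(e^{-D_\psi/2}\xi_j).$$
These elements have norm at most $2C$, and $\Omega_\psi y_j=\xi_j$. On $L^2(\tilde M)$ define
$$A_t\zeta=\frac1k\sum_jx_j\,\zeta\,\sigma_t^\varphi(y_j).$$
This operator commutes with $e$. We need three estimates.

First,
$$x_j\zeta_t\sigma_t^\varphi(y_j)=(x_jV_t\xi_j)u_t=\big(\langle V_t\xi_j,\xi_j\rangle\Omega_\psi+\xi_j^\sharp\otimes_\psi V_t\xi_j\big)u_t.$$
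The vectors $\xi_j^\sharp$ are pairwise orthogonal and have norm at most $C$. With $\lambda_t=\frac1k\sum_j\langle V_t\xi_j,\xi_j\rangle$ we get
$$\|A_t\zeta_t-\lambda_t\zeta_t\|\le C/\sqrt k.\tag{3.1}$$
By the choice of $E$, we have $|\lambda_{t_n}|\ge|c|/4$ for all large $n$.

Second, by (F3), on the range of $1-e$ we have $A_t=\frac1k\sum_jx_j\otimes b_j$. Here the first leg is $L^2(M)=\mathcal F(K)$ and $\|b_j\|\le2C$. For pairwise orthogonal $\eta_j\in K$, (2.1) gives
$$\Big\|\sum_j\ell_\psi(\eta_j)\otimes b_j\Big\|^2\le\sum_j\|\eta_j\|^2\|b_j\|^2.$$
Apply this to the creation part of $A_t$ and to the adjoint of its annihilation part. The result is
$$\|A_t(1-e)\|\le4C^2/\sqrt k.\tag{3.2}$$

Third, $\Theta_\varepsilon\zeta_t=(\Theta_\varepsilon\Omega_\psi)\theta_\varepsilon(u_t)=\theta_\varepsilon(u_t)\tilde\Delta^{it}\Theta_\varepsilon\Omega_\psi$. Use the first expression for left multiplication and the second for right multiplication. For all $t$ this gives
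$$\|\Theta_\varepsilon A_t\zeta_t-A_t\Theta_\varepsilon\zeta_t\|\le d_k(\varepsilon),\tag{3.3}$$
where
$$d_k(\varepsilon)=2C\max_j\Big(\|(\theta_\varepsilon(x_j)-x_j)\Theta_\varepsilon\Omega_\psi\|+\|(\Theta_\varepsilon\Omega_\psi)(\theta_\varepsilon(y_j)-y_j)\|\Big).$$
For fixed $k$, we have $d_k(\varepsilon)\to0$ as $\varepsilon\to0$.

By (3.1)–(3.3), for all $\varepsilon$ and all $n\ge n_0(k)$,
$$\frac{|c|}4\,\|(1-e)\Theta_\varepsilon\zeta_{t_n}\|\le\frac{5C^2}{\sqrt k}+d_k(\varepsilon).$$
The constants $c$ and $C$ do not depend on $k$, so Step 1 follows.

*Step 2: arbitrary $\zeta$.*

Take any $\varepsilon_j\to0$ and any indices $n_j$. Abbreviate $\varepsilon=\varepsilon_j$ and $t=t_{n_j}$, and put $g_j=\tilde\sigma_{-t}(u_t^*\theta_\varepsilon(u_t))$. By Step 1,
$$\|g_j\Theta_\varepsilon\Omega_\psi-\Omega_\psi\|=\|\Theta_\varepsilon\zeta_t-\zeta_t\|\to0,$$
so $g_j\Omega_\psi\to\Omega_\psi$. The space $\Omega_\psi\tilde M$ is dense in $L^2(\tilde M)$, since the closure of $\Omega_\psi M$ contains $\Omega_\varphi$. Hence the unitaries $g_j$ tend to $1$ $*$-strongly. By (2.3),
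$$\|\Theta_\varepsilon\Delta_\psi^{it}\zeta-\Delta_\psi^{it}\zeta\|=\|g_j(\Theta_\varepsilon\zeta)g_j^*-\zeta\|\to0.$$
This is the required uniform convergence. ∎

## 4. An intertwiner

Fix a free ultrafilter $\omega$ on $\mathbb N$. Let $\mathcal E$ be the orthogonal complement of $L^2(M)$ in its Hilbert space ultrapower. It consists of the classes of bounded sequences that tend weakly to $0$ along $\omega$. Bounded operators on $L^2(M)$ act on $\mathcal E$ termwise, and compact operators act as $0$.

Suppose that $V_{t'_m}\to T'$ and that $\xi\in K$ has bounded spectral support. Put
$$\xi_m=(V_{t'_m}-T')\xi,\qquad\Xi=(\xi_m)_m\in\mathcal E,\qquad\Xi_t=\Delta_\psi^{it}\Xi,\qquad\xi^\flat=(1-T'^*T')^{1/2}\xi.\tag{4.1}$$
We describe the vectors $a\Xi_t$, for $a\in M$, first using $\mathcal F(K)$ and then using $\mathcal F(H)$.

**Lemma 3.**

1. *There is a constant $C$ such that $\|a\Xi_t\|\le C\|a\Omega_\psi\|$ and $\|\Xi_ta\|\le C\|\Omega_\psi a\|$ for all $a\in M$ and $t\in\mathbb R$.*
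2. *Suppose that $V_{t_n}\to T$ and that $a_n\to a$ is a bounded sequence in $M$. Then $a_n\Xi_{t_n}$ converges weakly to a vector of norm $\|a\Omega_\psi\|\,\|T\xi^\flat\|$.*

*Proof.* We have
$$V_t\xi_m=s_\psi(V_t\xi_m)\Omega_\psi=\Omega_\psi\, s_\psi(e^{-D_\psi/2}V_t\xi_m).$$
Both operators are bounded uniformly in $t$ and $m$. This proves (1).

Let $x$ be a polynomial in the generators $s_\psi$. Since $\xi_m\to0$ weakly, (2.1) gives $\|[x,r_\psi(V_t\xi_m)]\|\to0$ as $m\to\infty$. Also $(V_{t'_m}-T')^*(V_{t'_m}-T')\to1-T'^*T'$. Hence
$$\langle x\Xi_t,\Xi_{t'}\rangle=\psi(x)\langle V_t\xi^\flat,V_{t'}\xi^\flat\rangle.$$
By (1), this identity extends to all $x\in M$. So $a\Omega_\psi\otimes V_t\xi^\flat\mapsto a\Xi_t$ extends to an isometry from $L^2(M)\otimes\overline{\operatorname{span}}\{V_t\xi^\flat\}$ into $\mathcal E$. Now (2) follows, because $a_n\Omega_\psi\otimes V_{t_n}\xi^\flat\to a\Omega_\psi\otimes T\xi^\flat$ weakly. ∎

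Let $\mathcal N=\{\beta\in\mathcal E:\ell(h)^*\beta=0\text{ for all }h\in H\}$. As in the Wold decomposition, the map
$$(h_1\otimes\dots\otimes h_k)\otimes\beta\longmapsto\ell(h_1)\cdots\ell(h_k)\beta$$
embeds $\mathcal F(H)\otimes\mathcal N$ isometrically into $\mathcal E$. On this subspace:

- The operators $\ell(h)$ and $\ell(h)^*$ act on the first leg.
- The operators $r(h)$ and $r(h)^*$ act on the second leg. Indeed, by (2.1) they commute on $\mathcal E$ with all $\ell(g)$ and $\ell(g)^*$.
- The operator $\Delta_\varphi^{it}$ preserves $\mathcal N$ and acts as $\Delta_\varphi^{it}\otimes\Delta_\varphi^{it}$.

In particular, the unital C\*-algebra $\mathcal A$ generated by the $s(h)$ multiplies from the left through the first leg and from the right through the second.

**Lemma 4.** *Suppose that $T'|_{K_c}\ne0$. Then $\Xi\in\mathcal F(H)\otimes\mathcal N$, and there are contractions $Y_t$ on $\mathcal N$ such that*
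$$a\Xi_t=(aW_t\otimes Y_t)\Xi\qquad(a\in M,\ t\in\mathbb R).$$

*Proof.* We show by induction that $\Pi_k\mathcal E\subset\mathcal F(H)\otimes\mathcal N$. We have $\Pi_0\mathcal E=0$. Let $k\ge1$, let $\beta\in\Pi_k\mathcal E$, and let $(e_i)$ be an orthonormal basis of $H$. The projections $\ell(e_i)\ell(e_i)^*$ are pairwise orthogonal, and
$$\beta-\sum_i\ell(e_i)\ell(e_i)^*\beta\in\mathcal N,$$
where the sum converges in $\mathcal E$. Since $\ell(e_i)^*\beta\in\Pi_{k-1}\mathcal E$, the induction step follows.

By Lemma 2, the sequence $(\xi_m)$ is tight. So $\Xi=\sum_k\Pi_k\Xi$ lies in $\mathcal F(H)\otimes\mathcal N$.

Fix $t$ and put $g=\sigma^\varphi_{-t}(u_t)$, so that $\Xi_t=\Delta_\varphi^{it}(g\Xi g^*)$. By Kaplansky's theorem, choose contractions $g_j\in\mathcal A$ with $g_j\to g$ $*$-strongly. By Lemma 3(1), $g_j\Xi g_j^*\to g\Xi g^*$ in norm.

On the other hand, $g_j\Xi g_j^*=(g_j\otimes R_j)\Xi$ for contractions $R_j$ on $\mathcal N$. If $R$ is a weak cluster point of $(R_j)$, then $g\Xi g^*=(g\otimes R)\Xi$. Since $\Delta_\varphi^{it}g=W_t$, the formula holds for $a=1$ with $Y_t=\Delta_\varphi^{it}R$. It then holds for $a\in\mathcal A$, and for all $a\in M$ by Kaplansky's theorem and Lemma 3(1). ∎

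Call a sequence $(t_n)$ **admissible** if $|t_n|\to\infty$, the limits
$$U_{t_n}\to S,\qquad V_{t_n}\to T,\qquad W_{t_n}\to Z$$
exist, and $S|_{H_c}\ne0$ or $T|_{K_c}\ne0$. The existence of the limits can always be arranged by passing to a subsequence.

**Proposition 5.** *For every admissible sequence, $Z^*Z$ has a nonzero fixed vector.*

*Proof.* By symmetry, assume $T|_{K_c}\ne0$. The restriction of $V$ to $K'=K_c\cap(\ker T)^\perp$ is not mixing. By Lemma 1, after passing to a subsequence, we find $V_{t'_m}\to T'$ on $K$ with $T'|_{K'}$ nonzero and not isometric.

Choose $\xi\in K'$ of bounded spectral support with $\xi^\flat\ne0$, and use the notation (4.1). Since $T$ is injective on $K'$, we have $T\xi^\flat\ne0$.

Let $Y=\lim_\omega Y_{t_n}$. By Lemma 4, the weak limit of $\Xi_{t_n}$ is $(Z\otimes Y)\Xi$. By Lemma 3(2), this limit is nonzero. Hence $(1\otimes Y)\Xi\ne0$. Pairing the second leg of $(1\otimes Y)\Xi$ with a suitable vector of $\mathcal N$ gives a nonzero vector $\eta\in L^2(M)$.

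Let $a_n\to0$ be a bounded sequence in $M$, and put $B=\lim_\omega a_nW_{t_n}$. The same two lemmas give $(B\otimes Y)\Xi=0$. Therefore $B\eta=0$, that is,
$$a_nW_{t_n}\eta\to0\quad\text{weakly along }\omega.\tag{4.2}$$

Now let $b\in M$ and put $b_n=u_{t_n}\sigma^\varphi_{t_n}(b)$. Since $b_n\Omega_\varphi=W_{t_n}b\Omega_\varphi$, the sequence $(b_n)$ converges weakly to some $b_\infty\in M$, and $b_\infty\Omega_\varphi=Zb\Omega_\varphi$. Apply (4.2) with $a_n=(b_n-b_\infty)^*$ and pair with $\Omega_\varphi$:
$$0=\lim_\omega\big\langle W_{t_n}\eta,\ W_{t_n}b\Omega_\varphi-Zb\Omega_\varphi\big\rangle=\langle\eta-Z^*Z\eta,\ b\Omega_\varphi\rangle.$$
As $b$ is arbitrary, $Z^*Z\eta=\eta$. ∎

## 5. A common free factor

For an admissible sequence put
$$H_1=\ker(1-S^*S),\qquad K_1=\ker(1-T^*T),\qquad P=\Gamma(H_1),\qquad Q=\Gamma(K_1).$$

**Proposition 6.** *There is a nonzero partial isometry $v\in M$, with $p=v^*v\in P$ and $q=vv^*\in Q$, such that*
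$$vPv^*=qQq,\qquad v\mathcal F(H_1)v^*=q\mathcal F(K_1)q,\qquad u_t\sigma^\varphi_t(v)=vw_t$$
*for unitaries $w_t\in pPp$. Moreover, one of the following holds.*

- (i) *Both $U|_{H_1}$ and $V|_{K_1}$ are trivial (possibly zero).*
- (ii) *Both are nontrivial, and $v$ is unitary.*

*Proof.* On $M_2(M)$ consider the flow
$$\alpha_t\begin{pmatrix}a&b\\c&d\end{pmatrix}=\begin{pmatrix}\sigma_t^\psi(a)&u_t\sigma_t^\varphi(b)\\ \sigma_t^\varphi(c)u_t^*&\sigma^\varphi_t(d)\end{pmatrix}.$$
It preserves the faithful normal state $\frac12(\psi(a)+\varphi(d))$. On the GNS space it is implemented by $\Delta_\psi^{it}\oplus W_t\oplus JW_tJ\oplus\Delta_\varphi^{it}$. Along $(t_n)$ these unitaries converge to
$$\mathbf Z=\mathcal F(T)\oplus Z\oplus JZJ\oplus\mathcal F(S).$$
Thus $\alpha_{t_n}$ and $\alpha_{-t_n}$ converge pointwise weakly to unital completely positive maps $\Phi_+$ and $\Phi_-$, implemented by $\mathbf Z$ and $\mathbf Z^*$. Put $\Phi=\Phi_-\Phi_+$. Since $\Phi$ preserves adjoints, (2.2) gives
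$$\mathcal R:=\{X:\Phi(X)=X\}=\{X:\alpha_{t_n}(X)\text{ converges $*$-strongly}\}.$$
The first description shows that $\mathcal R$ is weakly closed, and the second that it is a $*$-algebra. It is $\alpha$-invariant and contains the diagonal matrix units. By (F3), its diagonal corners are $Q$ and $P$.

For every $X$, the sequence $\Phi^k(X)$ converges weakly to an element of $\mathcal R$. The GNS vector of this element is the projection of the GNS vector of $X$ onto the fixed space of $\mathbf Z^*\mathbf Z$. By Proposition 5, the upper right corner $\mathcal X\subset M$ of $\mathcal R$ is therefore nonzero.

Polar decomposition gives a nonzero partial isometry $v\in\mathcal X$. Then $p\in P$, $q\in Q$ and $vPv^*=qQq$. By (F2), either (i) holds or both $P$ and $Q$ are type III factors. In the latter case $p\sim1$ in $P$ and $q\sim1$ in $Q$, so we can take $v$ unitary.

In both cases $\sigma^\varphi_t(p)=p$ and $\sigma_t^\psi(q)=q$. So $u_t\sigma_t^\varphi(v)\in\mathcal X$ is a partial isometry with the same supports as $v$. Hence $w_t=v^*u_t\sigma^\varphi_t(v)$ is a unitary of $pPp$ with the stated property.

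Finally, by (2.2), $\mathcal F(H_1)$ consists of the vectors on which $\Delta_\varphi^{it_n}$ converges in norm. Likewise $\mathcal F(K_1)$ consists of those on which $\Delta_\psi^{it_n}$ does. The elements $v_n=u_{t_n}\sigma^\varphi_{t_n}(v)$ converge $*$-strongly, and
$$\Delta_\psi^{it_n}(v\zeta v^*)=v_n(\Delta_\varphi^{it_n}\zeta)v_n^*,\qquad\Delta_\varphi^{it_n}(v^*\zeta v)=v_n^*(\Delta_\psi^{it_n}\zeta)v_n.$$
Thus $v\mathcal F(H_1)v^*\subset\mathcal F(K_1)$ and $v^*\mathcal F(K_1)v\subset\mathcal F(H_1)$. This gives the remaining equality. ∎

## 6. Proof of Theorem A

In this section measures are taken up to equivalence, and $\le$ means absolute continuity. The spectral type of a tensor product is the convolution of the types, and that of a direct sum is their join. We write $\check\nu$ for the reflection of $\nu$.

By [HSV, Theorem A], we may assume that neither $\mu_U$ nor $\mu_V$ has an atom other than $0$. By hypothesis, admissible sequences exist.

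### Three identities

Fix an admissible sequence and apply Proposition 6. Let $\mu_0$ be the type of $U$ on $H\ominus H_1$. Let $\rho_1$, $\kappa$ and $\gamma$ be the types of $\Delta_\varphi^{it}$ on $\mathcal F(H_1)$, on the space $\mathcal K$ of (F3), and on $\mathcal F(H)\ominus\mathcal F(H_1)$. Then
$$\kappa=\mu_0\vee(\mu_0*\mu_0*\rho_U),\qquad\gamma=\rho_1*\kappa=\mu_0*\rho_U,\qquad\gamma*\kappa\le\kappa\le\gamma.\tag{6.1}$$
Define $\mu_0',\rho_1',\kappa',\gamma'$ in the same way for $V$.

Let $\nu_0$ be the type of $\zeta\mapsto w_t\Delta_\varphi^{it}\zeta$ on $p\mathcal F(H_1)$, and put $z_t=vw_tv^*\in qQq$. The representation $\zeta\mapsto(\Delta_\psi^{it}\zeta)z_t$ on $\mathcal F(K_1)q$ also has type $\nu_0$. Indeed, in case (ii) the two representations are conjugate by $\zeta\mapsto v\zeta v^*$. In case (i), $(w_t)$ is a one-parameter group, and both types are the class of its spectral measure.

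Conjugating by $J$, we see that $(\Delta_\varphi^{it}\,\cdot\,)w_t^*$ on $\mathcal F(H_1)p$ and $z_t^*\Delta_\psi^{it}$ on $q\mathcal F(K_1)$ both have type $\check\nu_0$.

By Proposition 6, the map $\zeta\mapsto v\zeta v^*$ is a unitary from
$$\mathcal L=p\big(\mathcal F(H)\ominus\mathcal F(H_1)\big)p\qquad\text{onto}\qquad\mathcal L'=q\big(\mathcal F(K)\ominus\mathcal F(K_1)\big)q.$$
By (2.3), it conjugates the two representations in each row of the following table. The types are computed from (F3).

| On $\mathcal L$ | Type | On $\mathcal L'$ | Type |
|---|---|---|---|
| $\Delta_\varphi^{it}\zeta$ | $\gamma$ | $z_t^*(\Delta_\psi^{it}\zeta)z_t$ | $\check\nu_0*\kappa'*\nu_0$ |
| $w_t\Delta_\varphi^{it}\zeta$ | $\nu_0*\gamma$ | $(\Delta_\psi^{it}\zeta)z_t$ | $\gamma'*\nu_0$ |
| $w_t(\Delta_\varphi^{it}\zeta)w_t^*$ | $\nu_0*\kappa*\check\nu_0$ | $\Delta_\psi^{it}\zeta$ | $\gamma'$ |

Thus
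$$\gamma=\check\nu_0*\nu_0*\kappa',\qquad\nu_0*\gamma=\nu_0*\gamma',\qquad\gamma'=\check\nu_0*\nu_0*\kappa.\tag{6.2}$$

If some admissible sequence falls under case (i), then $\kappa=\gamma$ and $\kappa'=\gamma'$. Then (6.2) gives $\gamma=\gamma'$, and so $\rho_U=\delta_0\vee\gamma=\rho_V$. We may therefore assume that every admissible sequence falls under case (ii).

### Exhaustion

Let $H'$ be the intersection of $H_c$ with all the spaces $H_1$, as the admissible sequence varies. We claim that $H'=0$.

Otherwise $U|_{H'}$ is not mixing, since any admissible limit $S$ is isometric on $H'$. Lemma 1 then provides an admissible sequence whose limit is not isometric on $H'$. This contradicts the definition of $H'$.

So the spaces $H\ominus H_1$, together with the fixed vectors, span $H$. The same argument applies to $K$. By separability, there is a countable family of admissible sequences over which
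$$\mu_U\le\delta_0\vee\bigvee\mu_0,\qquad\mu_V\le\delta_0\vee\bigvee\mu_0'.\tag{6.3}$$

### Conclusion

Let $\nu$ be the type of $W$ on $L^2(M)$. It does not depend on the choice of sequence. For each admissible sequence, $v$ is unitary and $v^*W_tv=w_t\Delta_\varphi^{it}$. Hence
$$\nu=\nu_0\vee(\nu_0*\gamma)=\nu_0\vee(\nu_0*\gamma').$$
By (6.1), $\nu*\mu_0\le\nu_0*\gamma\le\nu$, and likewise $\nu*\mu_0'\le\nu$. By (6.3) it follows that
$$\nu*\rho_U\le\nu,\qquad\nu*\rho_V\le\nu.$$

Return to an arbitrary admissible sequence. We now have $\nu_0*\rho_1\le\nu$, and so
$$\nu_0*\gamma=\nu_0*\rho_1*\kappa\le\nu*\kappa=(\nu_0*\kappa)\vee(\nu_0*\gamma*\kappa)=\nu_0*\kappa\le\nu_0*\gamma.$$
Thus $\nu_0*\kappa=\nu_0*\gamma$. Similarly $\nu_0*\kappa'=\nu_0*\gamma'$. Now (6.2) gives $\gamma=\gamma'$.

In particular $\mu_0\le\rho_V$ and $\mu_0'\le\rho_U$. By (6.3), $\mu_U\le\rho_V$ and $\mu_V\le\rho_U$. Both joint measure classes are closed under convolution, so they coincide. ∎

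## 7. Proof of Theorem B

**(1)** Let $T\in\Sigma(V)$ be a nonzero strict contraction. Every element of $\Sigma(V)$ is isometric on eigenvectors, so $K=K_c$. Hence $T$ is the limit of $V$ along an admissible sequence.

In Proposition 6 we then have $Q=\mathbb C$, so $q=1$ and $pPp=\mathbb Cp$. By (F2), $H_1=0$ and $P=\mathbb C$. Therefore $v$ is unitary and the $w_t$ are scalars. It follows that
$$\sigma_t^\psi(vxv^*)=v\sigma_t^\varphi(x)v^*\qquad(x\in M).$$
Two faithful normal states on a factor with the same modular group are equal. So $\psi\circ\operatorname{Ad}v=\varphi$, which says that $\pi'$ preserves the states.

Since $H_1=0$, the representation $U$ has no eigenvectors. Hence the centralizer $M^\varphi$ is $\mathbb C$, and $v$ is unique up to a scalar.

**(2)** Replace $\pi$ by $\pi'$. The two Fock structures now have the same vacuum $\Omega$ and the same modular operator $\Delta$.

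Suppose that $V_{t_n}\to T$, where $T$ is a strict contraction. Then $\Delta^{it_n}\to F:=\mathcal F(T)$, which is a strict contraction on $\Omega^\perp$. Hence $U_{t_n}$ converges to a strict contraction $S$, and $F=\mathcal F(S)$. The same holds with the roles of $U$ and $V$ reversed.

Put $H_+=(\ker S)^\perp\subset H$ and $K_+=(\ker T)^\perp\subset K$. Then
$$\mathcal F(H_+)=(\ker F)^\perp=\mathcal F(K_+).$$
We claim that $H_+=K_+$ as subspaces of $L^2(M)$.

Take $\xi\in K_+$ and $h\in H$ of bounded spectral support, and take $\beta\in\Omega^\perp$. Define $\Xi$ by (4.1) with $t'_m=t_m$. Put
$$h_n=(U_{t_n}-S)h,\qquad\boldsymbol\beta=\big((\Delta^{it_m}-F)\beta\big)_m\in\mathcal E.$$
The sequence $s(h_n)$ is bounded and tends weakly to $0$. Lemma 3(2), applied with $a_n=s(h_n)^*$, gives
$$\langle\Xi_{t_n},s(h_n)\boldsymbol\beta\rangle\to0.$$

The conjugate-linear map $g\mapsto\ell(g)^*\boldsymbol\beta$ is Hilbert–Schmidt, since $\sum_i\|\ell(e_i)^*\boldsymbol\beta\|^2\le\|\boldsymbol\beta\|^2$. As $h_n^\sharp\to0$ weakly, we get $\|\ell(h_n^\sharp)^*\boldsymbol\beta\|\to0$. Therefore
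$$\langle\Xi_{t_n},\ell(h_n)\boldsymbol\beta\rangle\to0.\tag{7.1}$$

We now compute this limit in $\mathcal F(H)$. The constant term $\Delta^{it_n}T\xi$ in $\Xi_{t_n}$ is orthogonal to $\ell(h_n)\boldsymbol\beta\in\mathcal E$. So
$$\begin{aligned}
\langle\Xi_{t_n},\ell(h_n)\boldsymbol\beta\rangle&=\lim_m\big\langle\Delta^{it_n}\xi,\ U_{-t_m}h_n\otimes(1-\Delta^{-it_m}F)\beta\big\rangle\\
&=\big\langle\Delta^{it_n}\xi,\ S^*h_n\otimes(1-F^*F)\beta\big\rangle\\
&=\big\langle\xi,\ S^*(1-U_{-t_n}S)h\otimes\Delta^{-it_n}(1-F^*F)\beta\big\rangle.
\end{aligned}$$
Letting $n\to\infty$ and using (7.1), we obtain
$$\big\langle\xi,\ S^*(1-S^*S)h\otimes F^*(1-F^*F)\beta\big\rangle=0.$$

Both $S$ and $F|_{\Omega^\perp}$ are strict contractions. So the first tensor factor runs through a dense subset of $H_+$, and the second through a dense subset of $\mathcal F(H_+)\ominus\mathbb C\Omega$. Thus $\xi\perp H_+^{\otimes k}$ for every $k\ge2$. Since $\xi\in\mathcal F(H_+)\ominus\mathbb C\Omega$, we conclude that $\xi\in H_+$. By density and symmetry, $H_+=K_+$.

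Taking closed spans over all such sequences, we see that the spaces of $U^{\rm vis}$ and $V^{\rm vis}$ coincide in $L^2(M)$. On this common space, both representations are restrictions of $\Delta^{it}$, and both conjugations are restrictions of $J$. This defines the orthogonal equivalence $O$. The elements $s_\psi(\xi)$ and $s(O\xi)$ agree on the separating vector $\Omega$, so they are equal.

**(3)** If $V^{\rm vis}=V$, then (2) shows that $\Gamma(U^{\rm vis})=\Gamma(U)$. By (F3), $U^{\rm vis}=U$. So $\pi'$ is the Bogoljubov isomorphism of an equivalence $O$ from $V$ onto $U$. Conversely, every such equivalence induces an isomorphism.

Taking $U=V$, every automorphism is the product of an inner automorphism and a Bogoljubov automorphism. The uniqueness in (1) shows that this decomposition is unique, which gives the description of $\operatorname{Out}(\Gamma(V))$. ∎

## 8. Proof of Corollary C

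In cases (a)–(c) it suffices to find a weak\* limit $\chi$ of characters $e^{it_nx}$ in $L^\infty(\mu_V)$ with $0<|\chi|<1$ almost everywhere. The corresponding operator in $\Sigma(V)$ is then an injective strict contraction, for any multiplicity function.

**(a)** Let $\mu_V$ be the law of $X=\sum_jX_j$. By Lemma 1, $e^{it_nx}\to\chi$ for some $\chi$ that is neither zero nor unimodular. Pass to a subsequence so that $e^{it_nx}$ converges at each of the countably many values of the $X_j$.

Then $e^{it_n(X_1+\dots+X_k)}$ converges almost surely to a unimodular random variable $f_k$. Hence $\bar f_k\,\chi(X)$ is the weak limit of $\exp(it_n\sum_{j>k}X_j)$, and so it is measurable with respect to $(X_j)_{j>k}$. By Kolmogorov's zero–one law, $|\chi|$ is a constant $c$. By the choice of $\chi$, we have $0<c<1$.

**(b)** Let $(f_j)$ be dense in $C[-1,1]$. Let $\mathcal O_N$ be the set of symmetric probability measures $\mu$ on $[-1,1]$ for which some $t$ satisfies
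$$\Big|\int\big(e^{itx}-\tfrac12\big)f_j\,d\mu\Big|<\frac1N\qquad(j\le N).$$
This set is weak\* open.

To see that it is dense, fix $\mu$. For large $t$, choose symmetric probability measures $\mu_t^\pm$ on $\{x\in[-1,1]:e^{itx}=\pm1\}$ that converge to $\mu$ as $t\to\infty$. Then $\mu_t=\frac34\mu_t^++\frac14\mu_t^-$ converges to $\mu$, while
$$\big(e^{itx}-\tfrac12\big)\mu_t=\tfrac38(\mu_t^+-\mu_t^-)\to0.$$
So $\bigcap_N\mathcal O_N$ is a dense $G_\delta$. For each of its members, $\chi=\frac12$ is a weak\* limit of characters.

**(c)** If $T$ is an injective normal strict contraction, then so is $\bigoplus_{k\ge1}T^{\otimes k}$. This property passes to multiples and to subrepresentations.

**(d)** Mild mixing means that $V_{t_n}\xi\to\xi$ with $|t_n|\to\infty$ forces $\xi=0$. Suppose that $V_{t_n}\to T$ with $|t_n|\to\infty$, and that $\|T\xi\|=\|\xi\|$. By (2.2), $(V_{t_n}\xi)$ is Cauchy. Taking differences $t_{n'}-t_n$ with $n'\gg n$ shows that $\xi=0$.

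So every limit at infinity is a strict contraction. All these limits vanish on the orthogonal complement of the visible part. That complement is therefore mixing, hence zero. ∎

**The Cantor measure.** The law $\mu$ of $\sum_j\pm3^{-j}$ is atomless and satisfies
$$\hat\mu(2\pi3^n)=\prod_{j\ge1}\cos(2\pi3^{-j})\ne0\qquad(n\ge0).$$
So it falls under (a). Along the sequence found there, the limit has modulus $c$ for $\mu$ and modulus $c^2$ for $\mu*\mu$. Hence $\mu\perp\mu*\mu$.

The orthogonal operators commuting with the representation $(\mu,n)$ are the measurable unitary fields with $O(-x)=\overline{O(x)}$. The assertions about $\mu$ in the introduction now follow from Theorem B(3).
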